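# The Mézard–Parisi exponents at finite $N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mézard and Parisi computed the wandering exponent of a $d$-dimensional elastic manifold in a random potential by first sending the number $N$ of transverse dimensions to infinity. We keep $N$ large but fixed, and treat $d=1,2,3$ at every temperature, including zero. For long-range correlations decaying like $|y|^{-\theta}$, we prove that the wandering exponent is exactly $(4-d)/(4+\theta)$, with upper and lower bounds that match up to constants. For short-range correlations, we prove that it is at most $\max\{0,1-d/2\}+o(1)$ as $N\to\infty$. In particular, the free energy of a directed polymer of length $L$ in $N+1$ dimensions has variance $O(L^{C/\sqrt{\log N}})$ at any disorder strength. Thus its KPZ fluctuation exponent tends to zero with the dimension.

## 1. Introduction

### 1.1 The model

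Let $d\in\{1,2,3\}$. A configuration is a map $u:\Lambda\to\mathbb R^N$, with elastic energy $\mathcal E(u)=(u,Au)$. We consider two geometries.

* **(T) The elastic manifold.** Here $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $A=\mu-\Delta$, with $L\ge3$ and $L^{-2}\le\mu\le1$. Put $\ell_*=\mu^{-1/2}$.
* **(P) The directed polymer.** Here $d=1$, $\Lambda=\{1,\dots,L\}$, $u_0=0$ and $\mathcal E(u)=\sum_x|u_x-u_{x-1}|^2$. The sum runs up to $L$ (free endpoint), or up to $L+1$ with $u_{L+1}=0$ (pinned endpoint). Put $\ell_*=L$.

We use the sup distance on $\Lambda$ and the Euclidean norm on $\mathbb R^N$. A *cube of radius $r$* is a set $Q(x,r)=\{y\in\Lambda:|y-x|\le r\}$.

Let $\nu$ be a finite measure on $(0,\infty)$. Let $W=(W_x)_{x\in\Lambda}$ be independent white noises on $\mathbb R^N\times(0,\infty)$ with intensity $dz\,\nu(d\lambda)$, and set
$$V_x(y)=\int\kappa(y-z,\lambda)\,W_x(dz,d\lambda).$$
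We assume that, for some $K$ and some $\theta>0$,
$$\|\kappa\|_2\le K,\qquad \|\kappa(\cdot+y,\cdot)-\kappa\|_2\le K|y|,\qquad \int_{|z|>\rho}\kappa^2\,dz\,d\nu\le K\rho^{-\theta}\quad(\rho\ge1).\tag{D$_\theta$}$$

White noise smoothed by a compactly supported Lipschitz function satisfies (D$_\theta$) for every $\theta$. The framework also contains the *isotropic correlators* of [MP, BK1, BK2]:
$$\mathbb E\,V_x(y)V_x(y')=B(|y-y'|^2),\qquad B(r)=\int e^{-\lambda^2r}\nu(d\lambda),\qquad \int\lambda^2d\nu<\infty .$$
For these, take $\kappa(z,\lambda)=(4\lambda^2/\pi)^{N/4}e^{-2\lambda^2|z|^2}$. By the exponential Markov inequality, the last integral in (D$_\theta$) is at most $(4/3)^{N/2}B(\rho^2)$. So (D$_\theta$) holds whenever $B(\rho^2)=O(\rho^{-\theta})$.

For $\beta\in[1,\infty)$ define
$$H(u)=\tfrac12\mathcal E(u)-\sum_xV_x(u_x),\qquad F=\beta^{-1}\log\int e^{-\beta H(u)}du,$$
and let $\langle\cdot\rangle$ be the Gibbs average. For $\beta=\infty$, $F=-\min H$ and $\langle\cdot\rangle$ is evaluation at the minimizer. Any fixed $\beta>0$, as well as the stiffness, external field and normalization used in [BK1], reduces to this setting by an affine change of $u$ and a rescaling of $V$.

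The symbols $\mathbb P$ and $\|\cdot\|_p$ refer to the joint law of the disorder and a Gibbs sample $u$. For $R\subset\Lambda$, let $\mathbb E_R$ average over $(W_x)_{x\in R}$, and put
$$\Phi_R=F-\mathbb E_RF .$$
In particular $\|\Phi_\Lambda\|_2^2=\operatorname{Var}F$.

### 1.2 Previous results

One expects $|u_x-u_y|\approx|x-y|^\zeta$, and energy fluctuations of order $\ell^\chi$ at scale $\ell$, where $\chi=2\zeta+d-2$. Taking $N\to\infty$ first, Mézard and Parisi [MP] predicted
$$\zeta=\max\{\zeta_0,\zeta_F\},\qquad \zeta_0=\max\Big\{0,\frac{2-d}2\Big\},\qquad \zeta_F=\frac{4-d}{4+\theta}.$$
The number $\zeta_F$ is the Flory exponent.

**The limit $N\to\infty$ taken first.** Ben Arous and Kivimae determined the free energy and the replica symmetric phase [BK1]. They then proved the exponent formula for $d=1$ [BK2]. They state there that they believe the order of limits does not matter.

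**Fixed $N$.**

* For polymers, Méjane [M] proved $\zeta\le3/4$. For a Brownian polymer with $\theta<2$ and $N\ge2$, Lacoin [L1] proved $3/(4+\theta)\le\zeta\le3/4$.
* For ground states with finite-range disorder and Dirichlet boundary conditions, Dembin, Elboim, Hadas and Peled [DEHP] proved $\max\{\zeta_0,\frac{4-d}{4+N}\}\le\zeta\le\frac{4-d}4$.
* In rotationally invariant first-passage percolation, a variance bound $L^{1-\varepsilon}$, for some $\varepsilon>0$, is due to Basu, Sidoravicius and Sly [BSS] in the plane and to Armstrong and Bou-Rabee [AB] in all dimensions.
* Exact exponents are known for non-stationary fractional Brownian potentials [DEP], and for some parameters of an undirected model with heavy-tailed Poisson traps [L2].

To my knowledge, no upper bound at strong disorder was known to approach the mean-field exponent as $N$ grows. Nor was a matching upper bound known for Gaussian disorder with decaying correlations.

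### 1.3 New results

The letters $C,c$ denote positive absolute constants. In particular, **they do not depend on $N$**. The constants $C',c'$, and those implicit in $\asymp$, may depend on $N$, $\zeta$ and the law of $V_x$. They never depend on $L$, $\mu$, $\beta$, or on the points and scales considered.

**Theorem 1 (upper bounds).** *Let $\zeta=\zeta_0+\varepsilon\in(\zeta_0,3/4]$ and $\chi=2\zeta+d-2$. Assume (D$_\theta$) with $\zeta\ge\zeta_F$. Suppose that*
$$N\ge N_0(\varepsilon):=\begin{cases}\exp(C\varepsilon^{-2}),&d=1,2,\\ (2/\varepsilon)^{C},&d=3.\end{cases}$$
*Then, in both geometries and for all $\beta\in[1,\infty]$,*
$$\|u_x-u_y\|_{2N}\le C'|x-y|^\zeta,\qquad \|u_x\|_{2N}\le C'\ell_*^\zeta,\qquad \|\Phi_R\|_N\le C'\ell^\chi .$$
*Here $R$ is any subset of a cube of radius $\ell\in[1,\ell_*]$.*

For example, consider the polymer with disorder satisfying (D$_2$), such as finite-range disorder of arbitrary strength. For all $N\ge C$,
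$$\operatorname{Var}F\le C'L^{C/\sqrt{\log N}},\qquad \max_x\mathbb E\langle|u_x|^2\rangle\le C'L^{1+C/\sqrt{\log N}} .$$

**Theorem 2 (the Flory exponent is exact).** *Take an isotropic correlator with $B(r^2)\asymp(1+r)^{-\theta}$, where $0<\theta<2$ if $d=1$, and $\theta>0$ is arbitrary if $d=2,3$. Let $\zeta=\zeta_F$, $\chi=2\zeta+d-2$ and $N\ge N_0(\zeta-\zeta_0)$. The following hold for $\ell_*\ge C'$ and all $\beta\in[1,\infty]$.*

*In (T), for $|x-y|\le c'\ell_*$ and $C'\le\ell\le\ell_*$,*
$$\mathbb E\langle|u_x-u_y|^2\rangle\asymp|x-y|^{2\zeta},\qquad \mathbb E\langle|u_x|^2\rangle\asymp\mu^{-\zeta},\qquad \|\Phi_{Q(x,\ell)}\|_2\asymp\ell^\chi .$$
*In (P),*
$$\max_x\mathbb E\langle|u_x|^2\rangle\asymp L^{6/(4+\theta)},\qquad \operatorname{Var}F\asymp L^{2(2-\theta)/(4+\theta)} .$$

In (T), define the upper wandering exponent at fixed $N$ by
$$\overline\zeta_N=\limsup_{|x|\to\infty}\ \limsup_{\mu\to0}\ \limsup_{L\to\infty}\ \frac{\log\mathbb E\langle|u_x-u_0|^2\rangle}{2\log|x|}.$$
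Define $\underline\zeta_N$ in the same way with lower limits.

**Corollary 3 (the limit $N\to\infty$ taken last).** *Fix $\beta<\infty$. Let $B(r)=(1+r)^{-\theta/2}$, or let $B(r)=e^{-r}$ and set $\zeta_F=0$. Then*
$$\lim_{N\to\infty}\underline\zeta_N=\lim_{N\to\infty}\overline\zeta_N=\max\{\zeta_0,\zeta_F\}.$$
*If $\zeta_F>\zeta_0$, both sequences are eventually constant. Otherwise the error is $O((\log N)^{-1/2})$ for $d=1,2$, and $O(N^{-c})$ for $d=3$.*

We do not decide whether the short-range polymer exponent equals $1/2$ at some finite $N$, which is the upper critical dimension problem. The proof uses the quadratic elastic energy, and does not cover polymers on $\mathbb Z^N$.

### 1.4 Idea of the proof

We measure all fluctuations in $L^N$. In this norm, a union bound over $e^{CN}$ events costs only an absolute constant.

Section 3 shows that the energy fluctuation of *one* cube controls the Euclidean oscillation of the surface on that cube. A random projection to $\mathbb R^d$ reduces this oscillation by a factor $\sqrt N$. So the same quantity controls the sum of the squared projected oscillations on $k\le N$ cubes.

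Section 4 shows that this sum in turn controls the energy fluctuation of all $k$ cubes together, up to a contribution from a smaller scale.

Roughly, then, $k$ cubes fluctuate no more than one does. But one cube is a union of $k$ much smaller cubes. Fluctuations therefore grow very slowly with the scale, except for the contribution of distant disorder, which produces $\zeta_F$.

Sections 3 and 4 are dimension-free forms of the two halves of the scaling relation, which is studied in [NP, Ch, DEHP]. The shift identity in Lemma 5 is the classical statistical tilt symmetry, and its use for both halves comes from [DEHP]. The new ingredients are the use of $N$-th moments with random projections, the surgery in Section 4, and the resulting closed inequality.

## 2. Preliminaries

Every Gaussian field below has variance and increments dominated by a multiple of those of $V_x$. It therefore has a continuous version of at most linear growth, and the growth constant has Gaussian tails. For a set $\mathcal S$ of configurations of positive Lebesgue measure, put
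$$F_{\mathcal S}=\beta^{-1}\log\int_{\mathcal S}e^{-\beta H}du .$$
This variable has all moments.

It suffices to treat $\beta<\infty$. Indeed, the minimizer of $H$ is almost surely unique, because $H(u)-H(u')$ has positive variance for $u\ne u'$ when $\kappa\ne0$ [KP, Lemma 2.6]. As $\beta\to\infty$, the Gibbs measure converges to the point mass at the minimizer, and $F$ converges in every $L^p$. Upper bounds pass to the limit by Fatou's lemma. Lower bounds pass to the limit by the uniform integrability that Theorem 1 provides.

We use Gaussian concentration in its standard form. Let $X$ be a centered Gaussian process with variance at most $s^2$ on $\mathcal S$, and let $h$ be deterministic. Then $\beta^{-1}\log\int_{\mathcal S}e^{\beta(X+h)}$ deviates from its mean by more than $t$ with probability at most $2e^{-t^2/2s^2}$.

Put $D(R)=\|\Phi_R\|_N$. Concentration and the identity $\Phi_{R\cup R'}=\Phi_R+\mathbb E_R\Phi_{R'}$ give
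$$D(R)\le CK\sqrt{N|R|},\qquad D(R\cup R')\le D(R)+D(R').\tag{1}$$

An *environment* is any random object with the law of $W$. Suppose two environments $W,W'$, coupled in any way, agree at all sites outside $R$. Then $\mathbb E_RF$ takes the same value on both, so
$$\mathbb P(|F(W)-F(W')|>2t)\le2\,\mathbb P(|\Phi_R|>t).\tag{2}$$

**Lemma 4 (locality).** *Let $R$, $\mathcal S$, $\rho\ge1$ and a Borel set $\mathcal K\subset\Lambda\times\mathbb R^N$ be deterministic. Suppose that $\mathcal K$ contains $(\Lambda\setminus R)\times\mathbb R^N$, and contains $(x,z)$ whenever $|z-u_x|\le\rho$ for some $u\in\mathcal S$. If two environments $W,W'$ agree on $\mathcal K$ (for all $\lambda$), then*
$$\mathbb P(|F_{\mathcal S}(W)-F_{\mathcal S}(W')|>t)\le4\exp\Big(-\frac{t^2\rho^\theta}{8K|R|}\Big).$$

*Proof.* For $u\in\mathcal S$, the noise outside $\mathcal K$ contributes variance at most $K|R|\rho^{-\theta}$ to $H(u)$. Apply concentration with deviation $t/2$ to each environment, conditionally on its restriction to $\mathcal K$. The two conditional means coincide. ∎

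For $w:\Lambda\to\mathbb R^N$, let $T_wW$ be the environment obtained by translating $W_x$ by $w_x$. Its potential is $V_x(\cdot-w_x)$.

**Lemma 5 (shifts).** *Let $w$ be deterministic and supported in $R$.*

*(a) We have $\|(u,Aw)\|_{2N}^2\le C\,\mathcal E(w)\,(D(R)+N)$.*

*(b) If $0<a\le1$ and $\mathcal E(w)\le at$, then $\mathbb P(|F(T_wW)-F(W)|>2t)\le4\,\mathbb P(2a|\Phi_R|>t)$.*

*Proof.* Write $X(w)=F(T_wW)-F(W)$. The change of variables $u\mapsto u+w$ gives
$$G(w):=\beta^{-1}\log\langle e^{-\beta(u,Aw)}\rangle=X(w)+\tfrac12\mathcal E(w).\tag{3}$$

(a) Normalize $\mathcal E(w)=1$, and let $s>0$. If $X(sw)\le s^2/4$, the Gibbs probability of $\{-(u,Aw)>s\}$ is at most $e^{\beta G(sw)-\beta s^2}\le e^{-s^2/4}$. Using (2) for both signs of $w$, we get
$$\mathbb P(|(u,Aw)|>s)\le2e^{-s^2/4}+4\,\mathbb P(8|\Phi_R|>s^2).\tag{4}$$
Integrating this tail bound proves (a).

(b) The function $G$ is convex and $G(0)=0$. Hence $-aG(-w/a)\le G(w)\le aG(w/a)$. By (3),
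$$|X(w)|\le a\max_\pm|X(\pm w/a)|+\mathcal E(w)/a .$$
Now apply (2) to the shifts $\pm w/a$. ∎

## 3. Small energy fluctuations imply flatness

In Sections 3–5, $\zeta$, $\chi$ and $\theta$ are as in Theorem 1.

**Lemma 6.** *Suppose that $D(R)+N\le b^2\ell^\chi$ whenever $R$ lies in a cube of radius $\ell\in[1,\ell_*]$. Then*
$$\|u_x-u_y\|_{2N}\le C\zeta^{-1}b\,|x-y|^\zeta,\qquad \|u_x\|_{2N}\le C\zeta^{-1}b\,\ell_*^\zeta .$$

*Proof.* The unit sphere of $\mathbb R^N$ has a $1/2$-net with at most $5^N$ points. Hence every random vector $v$ satisfies
$$\|v\|_{2N}\le2\sqrt5\,\sup_{|e|=1}\|e\cdot v\|_{2N}.$$
Let $w$ be a *scalar* function supported in $R$. By Lemma 5(a), the vector $(u,Aw)=\sum_xu_x(Aw)_x\in\mathbb R^N$ satisfies
$$\|(u,Aw)\|_{2N}^2\le C\,\mathcal E(w)\,(D(R)+N).\tag{5}$$

We now decompose $A^{-1}$ into pieces of finite range, in the spirit of [Ba]. Write $\omega=16\sin^2\phi\in(0,16]$. For $r=1,2,4,\dots$ set
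$$p_r(\omega)=\Big(\frac{\sin r\phi}{r\sin\phi}\Big)^2,\qquad q_r(\omega)=\frac{r^2}{16}\,p_r(\omega)^2 .$$
Then $p_r$ is a polynomial in $\omega$ of degree $r-1$, and $p_r\le\min\{1,16/(r^2\omega)\}$. Also $p_1=1$ and $p_r-p_{2r}=p_r\sin^2r\phi=\omega q_r$. Therefore
$$\sum_r\omega q_r(\omega)=1,\qquad 0\le q_r(\omega)\le Cr^2(1+r^2\omega)^{-2}.\tag{6}$$

The operator $A$ has an orthonormal eigenbasis $\psi_j$, consisting of plane waves in (T) and of sines in (P). Its eigenvalues $\omega_j$ lie in $[c\ell_*^{-2},16]$, and
$$|\psi_j(x)|^2\le CL^{-d},\qquad |\psi_j(x)-\psi_j(y)|^2\le CL^{-d}\omega_j|x-y|^2,\qquad \#\{j:\omega_j\le s\}\le CL^ds^{d/2}.$$
Summing over dyadic ranges of $\omega_j$, and using $d\le3$, gives
$$L^{-d}\sum_j\omega_j^m\,r^4(1+r^2\omega_j)^{-4}\le Cr^{4-2m-d}\qquad(m=1,2;\ r>0).\tag{7}$$

Take either $f=\delta_x-\delta_y$ and $h=|x-y|$, or $f=\delta_x$ and $h=\infty$. Put $w_r=q_r(A)f$. By (6), $(u,f)=\sum_r(u,Aw_r)$. The function $w_r$ is supported within distance $2r$ of the support of $f$.

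Suppose first that $r\le\ell_*$. Then (6) and (7) give $\mathcal E(w_r)\le Cr^{2-d}\min\{1,h/r\}^2$. The support of $w_r$ is covered by $C$ cubes of radius $r$. By (1) and (5),
$$\|(u,Aw_r)\|_{2N}\le Cb\,r^\zeta\min\{1,h/r\}.$$

Suppose next that $r>\ell_*$. On the spectrum of $A$ we have $q_r(\omega)\le C(\ell_*/r)^2\,\ell_*^2(1+\ell_*^2\omega)^{-2}$. The support of $w_r$ is covered by $C(r/\ell_*)^d$ cubes of radius $\ell_*$. So, in the same way,
$$\|(u,Aw_r)\|_{2N}\le Cb\,\ell_*^\zeta\min\{1,h/\ell_*\}\,(\ell_*/r)^{(4-d)/2}.$$

Since $0<\zeta\le3/4$, these bounds sum to at most $C\zeta^{-1}b\min\{h,\ell_*\}^\zeta$. ∎

Let $m=\lfloor N/d\rfloor$. A *random projection* is a $d\times N$ matrix $\Pi$ whose $j$-th row has independent uniform entries $\pm m^{-1/2}$ in columns $(j-1)m+1,\dots,jm$, and zeros elsewhere. It satisfies $\Pi\Pi^{\mathsf T}=I$ and $|\Pi v|_\infty\le|v|$.

Given cubes $Q_i$ with centers $x_i$, take random projections $\Pi_i$ that are independent of each other, of the disorder and of $u$. Define
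$$\operatorname{osc}_i(u)=\max_{x\in Q_i}|\Pi_i(u_x-u_{x_i})|_\infty,\qquad \Theta(u)=\sum_i\operatorname{osc}_i(u)^2 .$$
The next bound does not grow with the number of cubes. This is where a large $N$ is used.

**Lemma 7.** *Suppose that there are at most $N$ cubes, each of radius at most $\ell$, and that $\zeta N\ge4$. If $\|u_x-u_y\|_{2N}\le b_1|x-y|^\zeta$ for all $x,y$, then*
$$\|\Theta\|_N\le C\zeta^{-4}b_1^2\,\ell^{2\zeta}.$$

*Proof.* In each $Q_i$ choose $2^{-j}\ell$-nets, $j\ge0$, of size at most $C2^{jd}$. Take $\{x_i\}$ as the net of level $0$. Link each point of level $j\ge1$ to a nearest point of level $j-1$. Such a link has length at most $2^{1-j}\ell$. Every difference $u_x-u_{x_i}$ is a sum of increments along links, with at most one link from each level.

Let $U$ be the maximum of $2^{j\zeta/2}|u_x-u_y|$ over all cubes, all levels $j$ and all links $(x,y)$ of level $j$. Since $\zeta N\ge d+1$,
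$$\|U\|_{2N}^{2N}\le CN(2b_1\ell^\zeta)^{2N}\sum_{j\ge1}2^{j(d-\zeta N)}\le(Cb_1\ell^\zeta)^{2N}.$$

Condition on $u$, and write $\|Z\|_\psi=\inf\{s>0:\mathbb E[e^{Z^2/s^2}\mid u]\le2\}$. By Hoeffding's inequality, each coordinate of $\Pi_iv$ has $\psi$-norm at most $C|v|/\sqrt N$. Taking the maximum of $n$ variables costs a factor $C\sqrt{\log(n+1)}$ in this norm. Hence
$$\|\operatorname{osc}_i\|_\psi\le\frac{CU}{\sqrt N}\sum_{j\ge1}2^{-j\zeta/2}\sqrt j\le s,\qquad s:=\frac{C\zeta^{-2}U}{\sqrt N}.$$
The variables $\operatorname{osc}_i$ are conditionally independent, so $\mathbb E[e^{\Theta/s^2}\mid u]\le2^N$. Since $z^N\le N^Ne^z$ for $z\ge0$,
$$\mathbb E[\Theta^N\mid u]\le(2Ns^2)^N\le(C\zeta^{-4}U^2)^N .$$
Averaging over $u$ proves the lemma. ∎

## 4. Flatness implies small energy fluctuations

Define
$$D_k(\ell)=\max\{D(R):R\text{ can be covered by }k\text{ cubes of radius }\ell\}.$$
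Fix $a\in(0,1]$ and integers $M\ge100$ and $k\ge1$ such that
$$(M^d+1)^k\le2^N.\tag{8}$$
For now, $C'$ may also depend on $a,M,k$. They will be chosen in terms of $d$ and $\zeta$.

**Proposition 8.** *Let $M\le\ell\le\ell_*$. Let $Q_i=Q(x_i,\ell/10)$ be at most $k$ cubes whose centers are at mutual distances greater than $\ell$. Then every $R\subset\bigcup_iQ_i$ satisfies*
$$D(R)\le C\Big[aD_k(\ell)+D_k(\ell/M)+a^{-1}M^7\ell^{d-2}\|\Theta\|_N\Big]+C'\ell^\chi .$$

The proof compares $W$ with a copy that is resampled on $R$. Above each cube, a flat surface lies in one of $M^d$ periodic families of thin tubes. We copy the noise in those tubes into the resampled environment. We then tilt the whole environment, which changes $F$ very little. The surface in the tilted environment is again flat, so it meets the tilted tubes only above a few small cubes.

*Proof.* Let $W'$ be $W$ with the noises at the sites of $R$ independently resampled. Take the projections $\Pi_i$ independent of $(W,W')$. Let $C_1$ be the absolute constant in (11) below. For $t\ge t_0:=C_1kM^4\ell^\chi/a$, define $\rho$ by
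$$C_1kM^4\rho^2\ell^{d-2}=at .$$
Then $\rho\ge\ell^\zeta\ge1$. The assumption $\zeta\ge\zeta_F$ is equivalent to $d-\theta\zeta\le2\chi$. So the bound in Lemma 4 is at most
$$g(t):=4\exp\big(-t^2/(C'\ell^{2\chi})\big).$$
We apply Lemmas 4 and 5 and inequality (2) conditionally on the projections.

**Step 1: labels.** A *label* is a sequence $\sigma=(\sigma_i)$ with $\sigma_i\in\{0,\dots,M-1\}^d\cup\{*\}$, having at most $kM^{-d}$ entries equal to $*$. By (8) there are at most $2^N$ labels. For $\sigma_i\neq*$, let
$$\Gamma(\sigma_i)=\rho(\sigma_i+M\mathbb Z^d)\subset\mathbb R^d .$$
Distances in $\mathbb R^d$ are taken in the sup norm. Define
$$\mathcal S_\sigma=\{u:\operatorname{dist}(\Pi_iu_x,\Gamma(\sigma_i))\le2\rho\text{ for all }x\in Q_i\text{ and all }i\text{ with }\sigma_i\ne*\}.$$
This set has nonempty interior. Write $F_\sigma=F_{\mathcal S_\sigma}$, so that $F_\sigma\le F$.

Suppose $\Theta(u)\le kM^{-d}\rho^2$. Then $\operatorname{osc}_i(u)>\rho$ for at most $kM^{-d}$ indices. Give these indices the entry $*$. For the others, choose $\sigma_i$ with $\operatorname{dist}(\Pi_iu_{x_i},\Gamma(\sigma_i))\le\rho$. Then $u\in\mathcal S_\sigma$.

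If such configurations have Gibbs mass at least $1/2$, it follows that $e^{\beta F}\le2^{N+1}\max_\sigma e^{\beta F_\sigma}$. By Markov's inequality, every environment $\widetilde W$ that is independent of the projections therefore satisfies
$$\mathbb P\Big(F(\widetilde W)>\max_\sigma F_\sigma(\widetilde W)+2N\Big)\le\pi(t):=2\,\mathbb P\big(C_1a^{-1}M^{d+4}\ell^{d-2}\Theta>t\big).\tag{9}$$

**Step 2: copying the tubes.** Let $\mathcal K_\sigma$ be the set of pairs $(x,z)$ such that $x\in Q_i$ for some $i$, and either $\sigma_i=*$ or $\operatorname{dist}(\Pi_iz,\Gamma(\sigma_i))\le3\rho$. Let $Y^\sigma$ equal $W$ on $\mathcal K_\sigma$ and $W'$ elsewhere.

For fixed $\sigma$ and fixed projections, $Y^\sigma$ is an environment. It agrees with $W$ at all sites outside $R$. It also agrees with $W$ within distance $\rho$ of every $u\in\mathcal S_\sigma$. By Lemma 4,
$$\mathbb P\big(F_\sigma(W)>F(Y^\sigma)+t\big)\le g(t).\tag{10}$$

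**Step 3: tilting.** On $Q(x_i,\ell/5)$ set
$$w_x=\frac{M\rho}{\ell}\,\min\Big\{1,\,2-\frac{10|x-x_i|}\ell\Big\}\;\Pi_i^{\mathsf T}(x-x_i).$$
Set $w=0$ outside the disjoint union $R^+=\bigcup_iQ(x_i,\ell/5)$. In (P), multiply $w_x$ also by $\min\{1,Mx/\ell,M(L+1-x)/\ell\}$, and let $\partial$ be the set of sites where this factor is less than $1$. In (T), put $\partial=\emptyset$.

We have $|w_x|\le CM\rho$, and $w$ changes by at most $CM^2\rho/\ell$ across each edge, including boundary edges. In (T) we also have $\mu\le\ell^{-2}$. Hence
$$\mathcal E(w)\le C_1kM^4\rho^2\ell^{d-2}=at,\qquad \Pi_iw_x=\frac{M\rho}\ell(x-x_i)\quad\text{for }x\in Q_i\setminus\partial .\tag{11}$$
Write $T=T_w$. Lemma 5(b) gives, for $\widetilde W=W'$ and for each $\widetilde W=Y^\sigma$,
$$\mathbb P\big(|F(T\widetilde W)-F(\widetilde W)|>2t\big)\le4\,\mathbb P(2a|\Phi_{R^+}|>t).\tag{12}$$

For each fixed $\sigma$, the conditional law of $TY^\sigma$ given the projections is the law of $W$. So $TY^\sigma$ is independent of the projections, and (9) applies to it.

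**Step 4: the crossings.** For two labels $\sigma,\tau$, let $O=O(\sigma,\tau)\subset\Lambda$ be the union of the following sets:

* the set $\partial$;
* the cubes $Q_i$ for which $\sigma_i=*$ or $\tau_i=*$;
* for every other $i$, the set $\{x\in Q_i:\operatorname{dist}(\tfrac M\ell(x-x_i),\,\tau_i-\sigma_i+M\mathbb Z^d)\le6\}$.

The set $O$ depends neither on $t$ nor on the projections.

We cover $O$ by cubes of radius $\ell/M$. Two such cubes cover $\partial$. There are at most $2kM^{-d}$ sets of the second kind, and each needs $CM^d$ cubes. In a set of the third kind, $\frac M\ell(x-x_i)$ stays in $[-M/10,M/10]^d$, so at most one point of the coset is relevant. That set thus has diameter at most $12\ell/M$, and needs $C$ cubes. In total $Ck$ cubes suffice, and (1) gives
$$D(O)\le CD_k(\ell/M).\tag{13}$$

Let $Z^{\sigma\tau}$ equal $TY^\sigma$ at the sites of $O$, and $TW'$ at all other sites. Given the projections, the pairs $(Y_x^\sigma,W'_x)$ are independent over $x$. So $Z^{\sigma\tau}$ is an environment. By (2),
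$$\mathbb P\big(F(Z^{\sigma\tau})>F(TW')+2t\big)\le2\,\mathbb P(|\Phi_O|>t).\tag{14}$$

The environments $Z^{\sigma\tau}$ and $TY^\sigma$ can differ only at points $(x,z)$ with $x\in R\setminus O$ and $(x,z-w_x)\in\mathcal K_\sigma$. We claim that every such point has $|z-u_x|>\rho$ for all $u\in\mathcal S_\tau$. Otherwise, with $x\in Q_i$, we would have both
$$\operatorname{dist}(\Pi_iz,\Gamma(\tau_i))\le3\rho\qquad\text{and}\qquad \operatorname{dist}(\Pi_iz-\Pi_iw_x,\Gamma(\sigma_i))\le3\rho .$$
Subtracting and using (11) would give $x\in O$, a contradiction. Lemma 4 therefore yields
$$\mathbb P\big(F_\tau(TY^\sigma)>F(Z^{\sigma\tau})+t\big)\le g(t).\tag{15}$$

**Step 5: conclusion.** Exclude the event in (9) for $W$ and for every $TY^\sigma$. Exclude also the events in (10), (12), (14) and (15) for all labels. Then, for suitable $\sigma$ and $\tau$,
$$\begin{aligned}
F(W)&\le F_\sigma(W)+2N&&\text{by (9)}\\
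&\le F(Y^\sigma)+2N+t&&\text{by (10)}\\
&\le F(TY^\sigma)+2N+3t&&\text{by (12)}\\
&\le F_\tau(TY^\sigma)+4N+3t&&\text{by (9)}\\
&\le F(Z^{\sigma\tau})+4N+4t&&\text{by (15)}\\
&\le F(TW')+4N+6t&&\text{by (14)}\\
&\le F(W')+4N+8t&&\text{by (12)}.
\end{aligned}$$
So for all $t\ge t_0$, the probability that $F(W)-F(W')>4N+8t$ is at most
$$C4^N\Big[\pi(t)+g(t)+\mathbb P(2a|\Phi_{R^+}|>t)\Big]+2\sum_{\sigma,\tau}\mathbb P(|\Phi_{O(\sigma,\tau)}|>t).$$
Multiply by $Nt^{N-1}$, integrate over $t\ge t_0$, and take $N$-th roots. The factor $4^N$ and the number of pairs of labels become absolute constants. We obtain
$$\|(F(W)-F(W'))_+\|_N\le4N+8t_0+C'\ell^\chi+C\Big[a^{-1}M^7\ell^{d-2}\|\Theta\|_N+aD(R^+)+\max_{\sigma,\tau}D(O)\Big].$$
By Jensen's inequality and the symmetry of $F(W)-F(W')$, $D(R)$ is at most twice the left side. Finally use $D(R^+)\le D_k(\ell)$ and (13). ∎

## 5. Proof of Theorem 1

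Take $k=n^d$ with an integer $n\ge3$. Assume (8), which implies $k\le N$, and assume $\zeta N\ge4$. For the given finite system, set
$$S=\sup_{1\le\ell\le\ell_*}\ell^{-\chi}D_k(\ell).$$
This is finite by (1). We show that $S\le S/2+C'$.

A cube of radius $\ell\in[1,\ell_*]$ is covered by $k$ cubes of radius $\max\{1,3\ell/n\}$. Also $D_k(1)\le C'$ by (1). So the hypothesis of Lemma 6 holds with
$$b^2=Cn^{-\chi}S+C'.\tag{16}$$
By Lemmas 6 and 7, any family of at most $k$ cubes of radius at most $\ell$ satisfies
$$\ell^{d-2}\|\Theta\|_N\le C\zeta^{-6}b^2\ell^\chi.\tag{17}$$

Let $M\le\ell\le\ell_*$, and let $R$ be covered by $k$ cubes of radius $\ell$. Choose a maximal subset of $R$ with mutual distances greater than $\ell/10$. It has at most $Ck$ points, and the cubes of radius $\ell/10$ around them cover $R$. Each point has at most $C$ others within distance $\ell$. By greedy coloring, the points split into $C$ classes, each consisting of at most $k$ points at mutual distances greater than $\ell$.

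Thus $R$ is a union of $C$ sets to which Proposition 8 applies. For $\ell<M$ we simply use $D_k(\ell)\le C'$. Together with (1), (16) and (17), this gives
$$S\le C_2\big(a+M^{-\chi}+a^{-1}M^7\zeta^{-6}n^{-\chi}\big)S+C',$$
where $C_2\ge1$ is an absolute constant. Choose, in this order,
$$a=\frac1{6C_2},\qquad M=\max\big\{100,\lceil a^{-1/\chi}\rceil\big\},\qquad n=\max\big\{3,\lceil(a^{-2}M^7\zeta^{-6})^{1/\chi}\rceil\big\}.$$
Then $S\le S/2+C'$, so $S\le2C'$. This proves the bound on $\Phi_R$. The bounds on $u$ follow from (16) and Lemma 6.

The only conditions on $N$ were $N\ge n^d\log_2(M^d+1)$ and $N\ge4/\zeta$. If $d=1,2$, then $\chi=2\varepsilon$, so $\log M\le C/\varepsilon$ and $\log n\le C/\varepsilon^2$. If $d=3$, then $\chi\ge1$, so $M\le C$ and $n\le C\varepsilon^{-6}$. This gives the stated $N_0$. ∎

## 6. Lower bounds

Assume the hypotheses of Theorem 2. Then Theorem 1 applies, and $d-\theta\zeta=2\chi$. In (T), let $\ell\in[1,\ell_*]$ be an integer, and let $J$ be a box of side $\ell$, with $\ell^d$ sites. In (P), let $\ell=L$ and $J=\Lambda$. Put
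$$s(\ell)=\max_{|x-y|\le\ell}\|u_x-u_y\|_2 .$$

The next lemma is a local form of Lacoin's inequality $\chi\ge(1-\theta\zeta)/2$ [L1], extended to general $d$. Its first step is an anti-concentration bound in the spirit of [CCK].

**Lemma 9.** *For $\rho\ge\max\{1,s(\ell)\}$ and $R\supset J$,*
$$\ell^{d/2}\rho^{-\theta/2}\le C'\,(1+\|\Phi_R\|_2)\,\log(2+\ell^\zeta/\rho).$$

*Proof.* For all $m,r>0$ we have $B(r^2)\le\nu((0,m/r])+e^{-m^2/2}B(r^2/2)$. Fix $m$ so large that the last term is at most $B(r^2)/2$ for all $r$. Taking $r=m\rho$ gives $\nu((0,1/\rho])\ge c'\rho^{-\theta}$.

Let $V^\rho_x$ be the part of $V_x$ generated by the noise with $\lambda\le1/\rho$. Define
$$X=\sum_{x\in J}V^\rho_x,\qquad Y(u)=\ell^{-d}\sum_{x\in J}X(u_x).$$
The stationary field $X$ has variance $\Sigma^2\ge c'\ell^d\rho^{-\theta}$, and
$$\mathbb E\,X(y)X(y')\ge\Sigma^2e^{-|y-y'|^2/\rho^2}.\tag{18}$$
The fields $V_x^\rho-\ell^{-d}X$, $x\in J$, are uncorrelated with $X$, and hence independent of it. So the process $H+Y$ and the variable $\mathbb E_RF$ are jointly independent of $X$.

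**Step 1: anti-concentration.** Let $\mathsf c(u,u')$ be the covariance function of $Y$. Then $\mathsf c(u,u)\le\Sigma^2$. By (18), Jensen's inequality and $\rho\ge s(\ell)$,
$$\mathbb E\langle\mathsf c(u,u)\rangle\ge\Sigma^2/e .$$
Let $u,u'$ be independent Gibbs samples. For smooth $\phi$ with $\phi$ and $\phi'$ bounded, Gaussian integration by parts gives
$$\mathbb E\big[\phi(\Phi_R)\langle Y\rangle\big]=\mathbb E\big[\phi'(\Phi_R)\langle\mathsf c(u,u')\rangle\big]+\beta\,\mathbb E\big[\phi(\Phi_R)\langle\mathsf c(u,u)-\mathsf c(u,u')\rangle\big].$$
Both Gibbs averages on the right are nonnegative, because $\mathsf c$ is positive semidefinite.

Put $t=2\|\Phi_R\|_2+1$. Apply the identity once with $\phi\equiv1$. Apply it again with a nondecreasing $\phi$ such that $0\le\phi\le3t$ and $\phi'=1$ on $[-t,t]$. Adding the results and using $\beta\ge1$, we get
$$(3t+1)\,\mathbb E\langle|Y|\rangle\ge\mathbb E\big[\langle\mathsf c(u,u)\rangle;\,|\Phi_R|\le t\big]\ge\Big(\frac1e-\frac14\Big)\Sigma^2 .\tag{19}$$

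**Step 2: an entropy bound.** By (19), it remains to show that, for each $x\in J$,
$$\mathbb E\langle|X(u_x)|\rangle\le C'\Sigma\log(2+\ell^\zeta/\rho).\tag{20}$$

Take $n=\lfloor L/\ell\rfloor^d$ disjoint translates $J+v_j$, ordered so that $v_1=0$ and $|v_j-v_{j-1}|\le\ell$. In (P), $n=1$. Let $X_j$ be the corresponding independent copies of $X$. For $z\in\mathbb Z^N$ put
$$G_j(z)=\Sigma^{-1}\sup\{|X_j(y)|:|y/\rho-z|_\infty\le1\}.$$
By (18), the field $\Sigma^{-1}X(\rho\,\cdot)$ has unit variance, and its increments have variance at most $2|y-y'|^2$. Dudley's bound and Gaussian concentration give $\mathbb Ee^{G_j(z)}\le C'$.

Let $q(z)$ be the probability on $\mathbb Z^N$ proportional to $(1+|z|)^{-N-1}$. Define a probability on sequences by $p(z_1,\dots,z_n)=q(z_1)\prod_{j\ge2}q(z_j-z_{j-1})$. Let $\hat z_j\in\mathbb Z^N$ be a nearest point to $u_{x+v_j}/\rho$. Bounding one term by the sum over all sequences gives
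$$\mathbb E\Big\langle p(\hat z)\,e^{\sum_jG_j(\hat z_j)}\Big\rangle\le\sum_zp(z)\prod_j\mathbb Ee^{G_j(z_j)}\le(C')^n .$$
We have $\|\hat z_j-\hat z_{j-1}\|_2\le C'$, since $\rho\ge s(\ell)$. Theorem 1 gives $\|\hat z_1\|_2\le C'(1+L^\zeta/\rho)$. Jensen's inequality now yields
$$\sum_j\mathbb E\langle G_j(\hat z_j)\rangle\le C'n+\mathbb E\langle-\log p(\hat z)\rangle\le C'n+C'\log(2+L^\zeta/\rho)\le C'n\log(2+\ell^\zeta/\rho).$$
The last step uses $\log(L/\ell)\le n$. By translation invariance, the $n$ terms on the left are equal. This proves (20). ∎

**Proof of Theorem 2.** All the upper bounds follow from Theorem 1.

Apply Lemma 9 with $R=J$ and $\rho=\max\{1,s(\ell)\}$. Since $\|\Phi_J\|_2\le C'\ell^\chi$, the ratio $\eta=\ell^\zeta/\rho$ satisfies $\eta^{\theta/2}\le C'\log(2+\eta)$. Hence $\eta\le C'$, and so
$$s(\ell)\ge c'\ell^\zeta\qquad\text{for }\ell\ge C'.\tag{21}$$
Taking $\ell=\lfloor\ell_*\rfloor$ gives $\max_x\|u_x\|_2\ge c'\ell_*^\zeta$. In (T), $\|u_x\|_2$ does not depend on $x$.

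Next apply Lemma 9 with $\rho=C'\ell^\zeta$, which is admissible by Theorem 1. It gives $\|\Phi_R\|_2\ge c'\ell^\chi$ for $R\supset J$ and $\ell\ge C'$. This proves the lower bounds on the energy fluctuations.

It remains to bound individual increments in (T). The function $\delta(v)=\|u_v-u_0\|_2$ is subadditive, and is invariant under permutations and reflections of the coordinates. Let $|v|=r\ge1$. Adding $v$ to a suitable reflection of itself shows that $\delta(2re)\le2\delta(v)$ for every coordinate vector $e$. For an integer $j\ge1$, every $z$ with $|z|\le jr$ is within distance $r$ of a point $2rm$ with $m\in\mathbb Z^d$ and $|m|\le j$. Hence
$$s(jr)\le2dj\,\delta(v)+C'r^\zeta .$$
Fix $j$ so large that (21) makes the left side at least twice the last term. Then $\delta(v)\ge c'r^\zeta$ whenever $jr\le\ell_*$. ∎

**Proof of Corollary 3.** If $\zeta_F>\zeta_0$, apply Theorem 2. Otherwise Theorem 1 gives $\overline\zeta_N\le\zeta_0+\varepsilon$ for small $\varepsilon$ and $N\ge N_0(\varepsilon)$. This yields the stated rates, once we show that $\underline\zeta_N\ge\zeta_0$.

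By (3), $\mathbb EG(sw)=s^2\mathcal E(w)/2$. Jensen's inequality, applied with both signs of $s$, gives
$$\mathbb E\langle\cosh(\beta s(u,Aw))\rangle\ge e^{\beta s^2\mathcal E(w)/2}.$$
The left side is finite for all $s$, by (4) and Gaussian concentration. Expanding at $s=0$ gives $\beta\,\mathbb E\langle(u,Aw)^2\rangle\ge\mathcal E(w)$.

Take $w=(A^{-1}f)e$, where $f=\delta_x-\delta_y$ and $e$ is a unit vector. By the Cauchy–Schwarz inequality, every nonzero scalar function $g$ satisfies
$$\beta\,\mathbb E\langle|u_x-u_y|^2\rangle\ge(f,A^{-1}f)\ge\frac{(f,g)^2}{(g,Ag)} .$$
Let $1\le|x-y|\le\ell_*$. Choose $g(z)=(|x-y|-|z-x|)_+$ if $d=1$, and $g=\delta_x$ if $d=2,3$. In both cases the right side is at least $c|x-y|^{2\zeta_0}$. ∎
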